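\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\B}{\mathcal{B}}
\newcommand{\Lp}{\mathcal{L}_p}
\newcommand{\Ip}{\mathcal{I}_p}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Tr}{\mathcal{T}}

\begin{document}

\title{\large\bf BRAIDS MODULO A LOCAL MOVE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the groups obtained from the braid groups by imposing a
local move, that is, by killing a fixed braid $w$ on adjacent strands. We
prove that these groups have Kazhdan's property (T) for all large numbers of
strands, whenever $w$ is not pure and has non-zero exponent sum. In particular,
Coxeter's quotients of the braid groups by the $m$-th powers of the half-twists
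are eventually Kazhdan exactly when $m$ is odd or $m=2$. As an application, for
a class of non-simple branched coverings of the disk of unbounded order, the
liftable powers of half-twists span the rational first homology of the group of
liftable braids.

\medskip\noindent
{\sl Key words and phrases\/}: braid group, local move, property (T), liftable
braid.

\smallskip\noindent
{\sl 2020 Mathematics Subject Classification\/}: 20F36, 22D55, 57M12.
\end{abstract}

\section*{Introduction}

Let $\B_n$ be the braid group on $n$ strands, with standard generators
$\sigma_1,\dots,\sigma_{n-1}$, and let $\B_\infty$ be the union of the $\B_n$.
A {\sl half-twist} is a conjugate of $\sigma_1$. The {\sl exponent sum} is the
homomorphism $\B_n\to\mathbb Z$ sending each half-twist to $1$. A braid is
{\sl pure} if it induces the trivial permutation of the strands.

Any braid $w\in\B_r$ determines a {\sl local move}, which inserts or deletes a
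copy of $w$ on $r$ adjacent strands. For $r\le n\le\infty$, the braids up to
this move form the group
$$\B_n(w)=\B_n/\langle\!\langle w\rangle\!\rangle .$$

Such groups occur in the theory of branched coverings. Given a branched
covering $p:F\to B^2$ with $n$ branch points, let $\Lp\subset\B_n$ be the group
of {\sl liftable braids}, those which lift to homeomorphisms of $F$ fixing the
boundary. It is the stabilizer of the monodromy of $p$, so it has finite index.
Let $\Ip$ be the normal subgroup of $\Lp$ generated by the liftable powers of
half-twists. Mulazzani and Piergallini \cite{MP} proved that $\Lp=\Ip$ when $p$
is simple, as a step in the study of the moves relating branched coverings of
$S^3$. The basic one of these moves, due to Montesinos, inserts $\sigma_1^3$ on
two strands labelled by non-commuting transpositions (see \cite{BW}). For simple
coverings of order $3$ the cube of every half-twist is liftable, so the action
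of $\B_n$ on their monodromies factors through $\B_n(\sigma_1^3)$.

Coxeter \cite{Cox} showed that $\B_n(\sigma_1^m)$, for $m\ge2$, is finite if and
only if $(n-2)(m-2)<4$. The infinite groups in this family have been studied
mostly through their linear representations. For $n$ small with respect to $m$,
the Burau representation makes them act on complex Euclidean or complex
hyperbolic spaces \cite{McM}. For $n$ large, the images of the Burau
representation at roots of unity are arithmetic groups of higher rank
\cite{Ven}.

\medskip

Recall that a finitely generated group has Kazhdan's {\sl property (T)} if and
only if each of its affine isometric actions on a real Hilbert space has a fixed
point. The property passes to quotients and to finite index subgroups, and it
forces the abelianization to be finite \cite{BHV}. The braid groups are very far
from it: for $n\ge3$ the pure braid group maps onto a non-abelian free group.
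Our main result says that a single local move is enough to change this.

\begin{thmA}
Let $w$ be a braid which is not pure and has non-zero exponent sum. Then there
exists $n_0$ such that $\B_n(w)$ has property {\rm(T)} for every $n\ge n_0$.
\end{thmA}

Both hypotheses hold if $w$ induces an odd permutation. If a normal subgroup
contains a non-pure braid and a braid with non-zero exponent sum, then one of
them or their product satisfies both hypotheses. Hence the theorem can be
restated as follows.

\begin{cor}
Let $\rho:\B_\infty\to Q$ be a surjective homomorphism onto a group with finite
abelianization. Then either all the braids in $\ker\rho$ are pure, or
$\rho(\B_n)$ has property {\rm(T)} for all large $n$.
\end{cor}

Neither hypothesis of Theorem A can be dropped. If the exponent sum of $w$ is
zero, then $\B_n(w)$ maps onto $\mathbb Z$. The role of the other hypothesis is
shown by Coxeter's groups, for which we get a complete answer.

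\begin{thmB}
Let $m\ge2$. The group $\B_n(\sigma_1^m)$ has property {\rm(T)} for all large
$n$ if and only if $m$ is odd or $m=2$. For even $m\ge4$ it fails to have
property {\rm(T)} whenever $n\ge4$, and for odd $m$ it fails to have it when
$n=2m$.
\end{thmB}

For odd $m$ these groups are infinite as soon as $n\ge6$. To our knowledge, none
of the infinite groups $\B_n(\sigma_1^m)$ was known to have property (T).

Going back to branched coverings, we obtain a homological form of the theorem of
\cite{MP} which does not require simplicity. The bound on the number of branch
points is independent of the order and of the monodromy group of the covering.

\begin{thmC}
For every odd $m\ge3$ there exists $n_0$ with the following property. Let
$p:F\to B^2$ be a branched covering with $n\ge n_0$ branch points, such that the
$m$-th power of every half-twist is liftable. Then $\Lp/\Ip$ has property
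{\rm(T)}, and the liftable powers of half-twists span $H_1(\Lp;\mathbb Q)$.
Moreover, for fixed $m$ and $n$, the Schreier graphs of the cosets of $\Lp$ in
$\B_n$ have a spectral gap which is uniform in $p$.
\end{thmC}

For fixed $m$ and large fixed $n$ there are such coverings of arbitrarily large
order (see Section \ref{powers/sec}). We do not prove that $\Lp=\Ip$ for them.
Our proof also gives no explicit value of $n_0$, since it includes a compactness
argument.

\medskip

The proof of Theorem A starts from an affine action and a point of minimal
positive energy, and produces a point of smaller energy. In Section
\ref{chains/sec} we study vectors fixed by the braids on infinitely many
strands. The move is used only there: it shows that one more strand can be added
to such an infinite family by an averaging operator, with exponentially small
error. In Section \ref{chords/sec} we free this statement from the position of
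the strands. In Section \ref{tree/sec} we arrange the strands along a weighted
binary tree, so that the displacement vectors of the generators are almost fixed
by the far part of a branch, and we average over the whole tree. Theorems B and
C are proved in Section \ref{powers/sec}.

The closest earlier results concern other groups. Kaluba, Kielak and Nowak
\cite{KKN} proved property (T) for ${\rm Aut}(F_n)$ with $n\ge6$, and we use
their idea that commuting generators contribute positive terms. Nitsche
\cite{Nit} gave a computer-free proof for large $n$, by taking limits of
harmonic cocycles. Fournier-Facio, Sauer and Schesler \cite{FSS} found an
algebraic criterion which also covers the higher Brin--Thompson groups. The
arguments of \cite{KKN} and \cite{Nit} use a symmetric group permuting the
generators. No such symmetry is available here, and the weighted tree replaces
it. Formula \eqref{indep/eq} below is a Hilbert space form of the braided
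independence of Gohm and K\"ostler \cite{GK}. Products of local operators
arranged in layers are standard in the study of spectral gaps, see \cite{AALV}.

\medskip

{\sl In Sections \ref{chains/sec}--\ref{tree/sec} we fix $w\in\B_r$ as in
Theorem A. The letter $C$ denotes positive constants which depend only on $w$
and may change from one occurrence to the next.}

\section{Actions of the infinite braid group\label{chains/sec}}

Let a group $\Gamma$ act by affine isometries on a real Hilbert space $\Hs$. We
write $g\cdot x=gx+b(g)$, where $x\mapsto gx$ is the linear part. An
{\sl average} is a finite convex combination of elements of $\Gamma$, regarded
in the real group algebra. The linear action and the map $b$ extend linearly to
averages. The linear part of an average is a contraction, and
$$b(MX)=b(M)+M\,b(X)$$
for all averages $M$ and $X$.

A {\sl chain} in $\Gamma$ is the sequence of the images of the standard
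generators under a homomorphism $\B_\infty(w)\to\Gamma$. We denote its terms by
$\sigma_1,\sigma_2,\dots$ again. Any tail of a chain is a chain. Given a chain,
let $\Gamma_{>i}$ be the subgroup generated by the $\sigma_j$ with $j>i$, and
let $P_i$ be the orthogonal projection onto the vectors fixed by the linear
action of $\Gamma_{>i}$. Then $P_0\le P_1\le\cdots$, and $\sigma_j$ commutes
with $P_i$ for $j<i$.

The following lemma contains all we need from the hypotheses on $w$.

\begin{lemma}\label{move/thm}
There is $\ell\ge1$, depending only on $w$, such that for every chain:
\begin{itemize}
\item[\rm(a)] $\sigma_1$ is a product of elements of\/ $\Gamma_{>1}$ and of at
most $\ell$ factors $\sigma_1^{\pm2}$;
\item[\rm(b)] $P_i\,b(g)=0$ for all $g\in\Gamma_{>i}$ and $i\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The subgroup $K\subset\B_r$ of the braids whose permutation fixes $1$ is
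generated by $\sigma_1^2,\sigma_2,\dots,\sigma_{r-1}$ (see \cite{Chow}). Its
complement is the double coset $K\sigma_1K$. Since $w$ is not pure, some
conjugate of $w$ belongs to this double coset. Hence $\sigma_1$ has the same
image in $\B_r(w)$ as an element of $K$, which gives (a).

The map $g\mapsto P_i\,b(g)$ is a homomorphism from $\Gamma_{>i}$ to $\Hs$. The
abelianization of $\Gamma_{>i}$ is finite, because the exponent sum of $w$ is
not zero. This gives (b).
\end{proof}

We put $\theta=(1-1/(2\ell^2))^{1/4}<1$. For $n\ge1$ we consider the elements
$$\beta_n=\sigma_n\cdots\sigma_2\,\sigma_1\,\sigma_2^{-1}\cdots\sigma_n^{-1},
\qquad J_n=\sigma_n\cdots\sigma_2\,\sigma_1^2\,\sigma_2\cdots\sigma_n .$$
The half-twist $\beta_n$ commutes with $\sigma_2,\dots,\sigma_{n-1}$. The element
$J_n$ commutes with $\sigma_1,\dots,\sigma_{n-1}$, so the $J_n$ commute with each
other. We define the average
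$$M(\sigma_1,\dots,\sigma_N)=\prod_{n=1}^N\frac{1+J_n}2 .$$

\begin{lemma}\label{average/thm}
For every chain, $M_N=M(\sigma_1,\dots,\sigma_N)$ satisfies
$\|M_NP_1-P_0\|\le\theta^N$ and $\|P_1M_N-P_0\|\le\theta^N$.
\end{lemma}

\begin{proof}
Put $P=P_1$ and $E_\nu=P\sigma_1^\nu P$ for $\nu=1,2$. We claim that, for any
linear combination $X$ of words in $\sigma_1,\dots,\sigma_{n-1}$,
\begin{equation}\label{indep/eq}
PX\beta_n^\nu P=PXP\,E_\nu .
\end{equation}
For $n'>n$, the element $\sigma_{n'}\cdots\sigma_{n+1}\in\Gamma_{>1}$ commutes
with $X$ and conjugates $\beta_n$ to $\beta_{n'}$. So the left hand side does not
change if $n$ is replaced by $n'$. If $v\in P\Hs$, then $\beta_{n'}^\nu v$ is
fixed by $\sigma_2,\dots,\sigma_{n'-1}$, and $P\beta_{n'}^\nu v=E_\nu v$. Hence
every weak limit point of the sequence $\beta_{n'}^\nu v$ lies in $P\Hs$ and
equals $E_\nu v$. This proves \eqref{indep/eq}.

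Since $\sigma_1\beta_2=\sigma_2\sigma_1$, formula \eqref{indep/eq} gives
$E_1^2=E_1$. An idempotent contraction is an orthogonal projection. The range of
$E_1$ consists of the $v\in P\Hs$ with $P\sigma_1v=v$, that is with
$\sigma_1v=v$. Therefore $E_1=P_0$.

The subspace $\Hs'=(P-P_0)\Hs$ is invariant under all the operators $PXP$, since
$P_0$ commutes with the chain. Let $v\in\Hs'$ be a unit vector. Then
$\langle\sigma_1v,v\rangle=\langle E_1v,v\rangle=0$, and Lemma \ref{move/thm}(a)
gives
$$\sqrt2=\|\sigma_1v-v\|\le\ell\,\|\sigma_1^2v-v\| .$$
By the parallelogram law,
$$\|\tfrac12(v+E_2v)\|^2\le\|\tfrac12(v+\sigma_1^2v)\|^2
\le1-\frac1{2\ell^2}=\theta^4 .$$

Let $Y_N$ be the restriction of $PM_N^*M_NP$ to $\Hs'$. We have
$M_N^*M_N=\frac14X(2+J_N+J_N^{-1})$, where $X=M_{N-1}^*M_{N-1}$ is self-adjoint
and commutes with $J_N$. Moreover $J_NP=\beta_N^2P$. So \eqref{indep/eq} and its
adjoint give
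$$Y_N=\tfrac14\,Y_{N-1}(1+E_2)+\tfrac14\,(1+E_2)^*\,Y_{N-1}.$$
Hence $\|Y_N\|\le\theta^2\|Y_{N-1}\|$, and $\|M_Nv\|\le\theta^N\|v\|$ on $\Hs'$.
This is the first inequality, because $M_NP_0=P_0$. The operator $M_N$ is normal,
so the same inequality holds for $M_N^*$, and taking adjoints we get the second
one.
\end{proof}

Next we show that, after projecting by $P_l$, the braids on the first $l$
strands have a fixed point, at a controlled distance from the origin.

\begin{lemma}\label{fixed/thm}
Assume that a chain satisfies $\|b(\sigma_j)\|\le Dj$ for all $j$. Then for
every $l\ge1$ there is $z\in P_l\Hs$ such that $\|z\|\le CDl^2$ and
$P_l\,b(g)=z-gz$ for all $g\in\langle\sigma_1,\dots,\sigma_{l-1}\rangle$.
\end{lemma}

\begin{proof}
Put $M_{i,N}=M(\sigma_i,\dots,\sigma_{i+N-1})$. Lemma \ref{average/thm}, applied
to a tail of the chain, gives $\|P_iM_{i,N}-P_{i-1}\|\le\theta^N$. We have
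$b(M_{i,N})-b(M_{i,N-1})=\frac12M_{i,N-1}b(J)$, where $J$ is a word of length
$2N$ in $\sigma_i,\dots,\sigma_{i+N-1}$. Since $P_{i-1}b(J)=0$ by Lemma
\ref{move/thm}(b), we get
$$\|P_i\,b(M_{i,N})-P_i\,b(M_{i,N-1})\|\le\theta^{N-1}ND(i+N).$$
So the limit $q_i=\lim_{N\to\infty}P_i\,b(M_{i,N})$ exists, and
$\|q_i\|\le CDi$. We put $z=q_1+\dots+q_l$.

In the rest of the proof $l$ is fixed and $N\to\infty$. All the averages that
occur are combinations of words of length $O(N^2)$ in the first $O(N)$ terms of
the chain. So their images under $b$ grow at most polynomially in $N$. We call
{\sl $i$-average} any $M=\gamma M_{i,N}\gamma^{-1}$, where
$\gamma\in\Gamma_{>i}$ is such a word. For an $i$-average $M$ and an average
$X$ as above, Lemma \ref{move/thm}(b) gives
\begin{align*}
P_i\,b(MX)&=P_i\,b(M_{i,N})+P_iM_{i,N}\,b(\gamma^{-1}X)\\
&=q_i+P_{i-1}b(\gamma^{-1}X)+o(1)=q_i+P_{i-1}b(X)+o(1).
\end{align*}
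Therefore, if $M^{(i)}$ is any $i$-average for $i=1,\dots,l$, then
\begin{equation}\label{limit/eq}
P_l\,b\big(M^{(l)}M^{(l-1)}\cdots M^{(1)}\big)\longrightarrow z .
\end{equation}
The same holds if a factor $\sigma_i$ is inserted immediately to the right of
$M^{(i)}$, because $P_{i-1}b(\sigma_iX)=P_{i-1}b(X)$.

Now fix $i<l$. For $j,d\ge1$, put
$$M_j^d=M(\sigma_{j+d}\cdots\sigma_{j+1}\,\sigma_j\,
\sigma_{j+1}^{-1}\cdots\sigma_{j+d}^{-1},\ \sigma_{j+d+1},\dots,
\sigma_{j+d+N-1}),$$
and $M_j^0=M_{j,N}$. Conjugation by $\sigma_{j+d}\cdots\sigma_{j+d+N-1}$ takes
$M_j^{d-1}$ to $M_j^d$, so $M_j^d$ is a $j$-average. The braid relations also
give the following three facts.
\begin{itemize}
\item[(1)] $M_i^{N+1}$ commutes with $M_{i+1,N}$, since each argument of the
former commutes with $\sigma_{i+1},\dots,\sigma_{i+N}$.
\item[(2)] $\sigma_iM_i^{N+1}\sigma_i^{-1}=M_{i+1}^N$, which is an
$(i+1)$-average.
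\item[(3)] $\sigma_iM_{i+1,N}\sigma_i^{-1}=\gamma M_{i,N}\gamma^{-1}$ with
$\gamma=\sigma_{i+1}^{-1}\cdots\sigma_{i+N}^{-1}$, which is an $i$-average.
Indeed, conjugation by $\sigma_i^{-1}\gamma$ takes $\sigma_j$ to $\sigma_{j+1}$
for $i\le j<i+N$.
\end{itemize}
Let $X$ be the product in \eqref{limit/eq}, with $M^{(i)}=M_i^{N+1}$ and
$M^{(j)}=M_{j,N}$ for $j\ne i$. The element $\sigma_i$ commutes with $M^{(j)}$
for $j\ge i+2$, and by (1)--(3)
$$\sigma_i\,M^{(i+1)}M^{(i)}=M_{i+1}^N\;(\gamma M_{i,N}\gamma^{-1})\;\sigma_i .$$
Hence both $P_l\,b(X)$ and $P_l\,b(\sigma_iX)$ tend to $z$. As
$P_l\,b(\sigma_iX)=P_l\,b(\sigma_i)+\sigma_iP_l\,b(X)$, we conclude that
$P_l\,b(\sigma_i)=z-\sigma_iz$. Both sides of the required equality are cocycles
on $\langle\sigma_1,\dots,\sigma_{l-1}\rangle$, so they agree on this group.
\end{proof}

The last lemma of this section recognizes the vectors which are close to being
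fixed by a chain.

\begin{lemma}\label{shift/thm}
For every chain and every $y\in\Hs$ we have
$\|y-P_0y\|\le\sum_{j\ge1}j\,\|\sigma_jy-y\|$.
\end{lemma}

\begin{proof}
We can assume that the sum $\Sigma$ on the right is finite. Let $\gamma_N$ be the
positive braid which exchanges the first $N$ strands with the next $N$ ones, as
two rigid blocks. It is a word containing each $\sigma_j$ at most $j$ times, so
$\|\gamma_Ny-y\|\le\Sigma$. For $j<N$ we have
$\gamma_N^{-1}\sigma_j\gamma_N=\sigma_{j+N}$, hence
$\|\sigma_j\gamma_Ny-\gamma_Ny\|=\|\sigma_{j+N}y-y\|$, which tends to $0$ as
$N\to\infty$. So any weak limit point of $\gamma_Ny$ is fixed by the chain and
has distance at most $\Sigma$ from $y$.
\end{proof}

\section{Half-twists about chords\label{chords/sec}}

Let $X$ be a finite or countable cyclically ordered set. We think of any finite
$I\subset X$ as a set of points on a circle in the plane, and we denote by $D_I$
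a small convex neighborhood of its convex hull. The braid groups of the disks
$D_I$ with marked points $I$ form a directed system. Let $\Gamma$ be the
quotient of its limit by the move $w$. If $X$ has $n$ points, then
$\Gamma=\B_n(w)$.

For distinct $x,y\in X$, let $\sigma_{xy}\in\Gamma$ be the half-twist about the
chord $xy$. These are the band generators of \cite{BKL}. For $R\subset X$, let
$\Gamma(R)$ be the subgroup generated by the $\sigma_{xy}$ with $x,y\in R$.
Given an action of $\Gamma$ on $\Hs$, let $P(R)$ be the orthogonal projection
onto the vectors fixed by the linear action of $\Gamma(R)$. We use three
standard facts.

\begin{itemize}
\item[(i)] If $R$ and $R'$ are {\sl unlinked}, that is contained in disjoint
intervals of the cyclic order, then $\Gamma(R)$ and $\Gamma(R')$ commute.
\item[(ii)] For distinct $x,y,z$ we have
$\sigma_{xz}=\sigma_{yz}^{\pm1}\sigma_{xy}\sigma_{yz}^{\mp1}$ for one choice ofthe sign. Hence, if $x$ and $z$ are joined by a simple path of $d$ chords, then
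$\sigma_{xz}$ is a word of length less than $2d$ in the half-twists about these
chords.
\item[(iii)] If a simple arc in $D_I$ passes through all the points of $I$, then
the half-twists about its subarcs between consecutive points form a system of
standard generators of the braid group of $D_I$.
\end{itemize}

\begin{lemma}\label{chain/thm}
Let $R\subset X$ be infinite, let $a\in X-R$, and let $J\subset R$ have $N$
points. Then there is a chain with $\Gamma_{>1}=\Gamma(R)$ and
$\Gamma_{>0}=\Gamma(R\cup\{a\})$, whose first $N$ terms are half-twists about
chords with endpoints in $J\cup\{a\}$.
\end{lemma}

\begin{proof}
Start with the path of $N$ chords which goes from $a$ through the points of $J$
in cyclic order. We prolong it through the remaining points of $R$, one at a
time. Suppose that it has reached the finite set $I\subset R$, and that all its
arcs except the first one lie in $D_I$, up to isotopy. Let $x\in R-I$. The path
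meets $D_{I\cup\{x\}}$ in a simple arc having only one endpoint on the boundary.
Such an arc does not separate the disk, so the path can be prolonged to $x$
inside it. By (iii), the half-twists about the arcs of the resulting infinite
path form the required chain.
\end{proof}

Fix an integer $h\ge2$ and put $t=\lceil\theta^{-2h}\rceil$. Let $B\subset X$
have between $2$ and $6h$ points, and let $S_B$ be the set of the half-twists
about the edges of a tree of chords with vertex set $B$. We define the average
\begin{equation}\label{gate/eq}
G_B=\bigg(\frac1{|S_B|}\sum_{s\in S_B}\frac{2+s+s^{-1}}4\bigg)^{t}.
\end{equation}
Its linear part is self-adjoint.

\begin{lemma}\label{gate/thm}
If $R\subset X$ is infinite and contains at least $h$ points of $B$, then
$$\|G_BP(R)-P(R\cup B)\|\le\delta,\qquad\hbox{where}\quad
\delta=Ch^5\theta^h .$$
\end{lemma}

\begin{proof}
Choose $J\subset R\cap B$ with $h$ points. Add the points of $B-R$ to $R$ one at
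a time, and at each step apply Lemmas \ref{chain/thm} and \ref{average/thm} with
this same $J$. The product $M$ of the resulting averages satisfies
$$\|MP(R)-P(R\cup B)\|\le6h\,\theta^h .$$
By (ii), $M$ is a convex combination of words of length at most $Ch^4$ in $S_B$.

Let $\Lambda$ be the operator in parentheses in \eqref{gate/eq}, so that
$0\le\Lambda\le1$. For $s\in S_B$ and a unit vector $v$,
$$\|(1-s^{\pm1})G_Bv\|^2\le4|S_B|\,\langle(1-\Lambda)\Lambda^{2t}v,v\rangle
\le\frac{2|S_B|}t .$$
Taking adjoints, $\|G_B(1-s^{\pm1})\|\le Ch\,\theta^h$. For a word $g$ of length
$d$, the element $1-g$ is a sum of $d$ terms of the form $(1-s^{\pm1})g'$. Hence
$\|G_B(1-M)\|\le Ch^5\theta^h$. Finally $G_BP(R\cup B)=P(R\cup B)$, so
$$G_BP(R)-P(R\cup B)=G_B(1-M)P(R)+G_B\big(MP(R)-P(R\cup B)\big),$$
and the lemma follows.
\end{proof}

\section{Braids modulo a non-pure move\label{tree/sec}}

This section is devoted to the proof of Theorem A. We keep the notation of
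Section \ref{chords/sec}, with $X=\{1,\dots,n\}$, $n\ge3h$ and $\Gamma=\B_n(w)$.
The integer $h$ will be chosen at the end.

Let $H$ be the largest integer such that $h(2^{H+1}-1)\le n$, and let $\Tr$ be
the complete rooted binary tree with vertices of depths $0,\dots,H$. We list its
vertices so that each one is followed by the whole subtree of its left child and
then by that of its right child. Since $n<3h(2^{H+1}-1)$, we can divide $X$ into
consecutive intervals $I_v$, one for each vertex $v$ in this order, with
$h\le|I_v|\le3h$. For a set $U$ of vertices, we put $I_U=\bigcup_{v\in U}I_v$.

If $U$ and $U'$ are disjoint connected sets of vertices, then $I_U$ and $I_{U'}$
are unlinked. Indeed, up to exchanging $U$ and $U'$, the top vertex of $U'$ is
not an ancestor of the top vertex of $U$. Then its subtree is an interval of the
list which contains $U'$ and misses $U$.

We join by a chord any two consecutive points of each $I_v$, and also the last
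point of $I_v$ to the first point of $I_u$ for each child $u$ of $v$. These
chords form a tree with vertex set $X$, and no two of them cross. Let $S$ be the
set of the half-twists about them. By (ii), $S$ generates $\Gamma$. We call two
distinct elements of $S$ {\sl adjacent} if their chords share an endpoint. Each
element is adjacent to at most four others, and commutes with all the remaining
ones. The {\sl depth} $d(s)$ of $s\in S$ is the depth of the vertex $v$ such
that $I_v$ contains the larger endpoint of its chord.

\medskip

Given an affine isometric action of $\Gamma$ on $\Hs$, we define the
{\sl energy} of $x\in\Hs$ by
$$\En(x)=\sum_{s\in S}2^{-d(s)}\,\|s\cdot x-x\|^2 .$$
We say that the action is {\sl harmonic} if $\En$ attains its minimum at $0$.
This is equivalent to
\begin{equation}\label{harmonic/eq}
\sum_{s\in S}2^{-d(s)}(s^{-1}-1)\,b(s)=0 .
\end{equation}

By a theorem of Shalom \cite[Theorem 6.1]{Sh}, a finitely generated group without
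property (T) has an orthogonal representation with a cocycle which is not a limit
of coboundaries. Project this cocycle onto the orthogonal complement of the
coboundaries, for the inner product
$\sum_s2^{-d(s)}\langle b(s),b'(s)\rangle$. We obtain a harmonic action with
$\En(0)>0$. Hence it is enough to prove that, for large $n$, every harmonic
action has $\En(0)=0$.

\medskip

{\sl From now on the action is assumed to be harmonic.} We denote by $\mu(s)$ the
maximum of $\|b(s')\|$, for $s'$ equal or adjacent to $s$.

\begin{lemma}\label{tails/thm}
If $s,s'\in S$ are not adjacent, then
$$\|(s'-1)\,b(s)\|\le C\,2^{-|d(s)-d(s')|/2}\max\{\mu(s),\mu(s')\}.$$
\end{lemma}

\begin{proof}
Since $s$ and $s'$ commute, $(s'-1)b(s)=(s-1)b(s')$. So the statement is
symmetric, and we can assume $d(s)\ge d(s')$. For the same reason,
$$\big\langle(s''^{-1}-1)b(s''),\,(s^{-1}-1)b(s)\big\rangle
=\|(s''-1)b(s)\|^2\ge0$$
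for every $s''\in S$ not adjacent to $s$. Take the inner product of
\eqref{harmonic/eq} with $(s^{-1}-1)b(s)$. Only the terms adjacent to $s$ can be
negative, and their total is at most $C\,2^{-d(s)}\mu(s)^2$ in absolute value.
Therefore $2^{-d(s')}\|(s'-1)b(s)\|^2\le C\,2^{-d(s)}\mu(s)^2$.
\end{proof}

We now define the competitor of the origin. For each edge $e=\{u,v\}$ of $\Tr$,
let $S_e\subset S$ consist of the generators whose chords have both endpoints in
$I_e=I_u\cup I_v$. Let $G_e$ be the average \eqref{gate/eq} for $B=I_e$ and
$S_B=S_e$. By (i), $G_e$ commutes with $\Gamma(I_U)$ for every connected set $U$
disjoint from $e$. Color the edges of $\Tr$ with three colors, so that edges of
the same color are disjoint. Let $\Pi$ be the product of all the $G_e$, with the
factors grouped by color, and put
$$\bar x=\Pi\cdot0=b(\Pi).$$

For a vertex $v$, let $\eta(v)$ be the sum of $\|b(s)\|^2$ over the $s\in S$
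whose chords have an endpoint in some $I_u$, with $u$ at distance at most $4$
from $v$. A path $v_0,\dots,v_L$ in $\Tr$ is {\sl monotone} if the depth is
increasing or decreasing along it. For such a path we put
$$\Nn^2=\sum_{j=0}^L\frac{\eta(v_j)}{(j+1)^2}.$$

\begin{lemma}\label{local/thm}
For each $h$ there is $L_0$, independent of $n$ and of the harmonic action, with
the following property. If $v_0,\dots,v_L$ is a monotone path with $L\ge L_0$ and
$s\in S_{\{v_0,v_1\}}$, then
$$\|s\cdot\bar x-\bar x\|\le\varepsilon\,\Nn,\qquad\hbox{where}\quad
\varepsilon=Ch^C\theta^h .$$
\end{lemma}

\begin{proof}
Put $k=8+\lceil6h\log_2(1/\theta)\rceil$, so that $k\le Ch$ and
$t\,2^{-k/2}\le2\theta^h$. We assume $L>k$.

\smallskip
{\sl Step 1. Reduction to a bounded number of factors.} Let $U$ be a connected
set of vertices. Read the factors of $\Pi$ from left to right, and keep $G_e$ if
$e$ meets $U$ or meets an edge already kept. Let $\Pi_U$ be the product of the
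kept factors. Their edges lie within distance $3$ of $U$. Each discarded factor
commutes with $\Gamma(I_U)$ and with all the kept factors on its left.

We apply this to $U=\{v_0,v_1\}$ and to $V=\{v_0,\dots,v_k\}$. We get
$$\Pi=\Pi''\,\Pi_V,\qquad\Pi_V=\Pi'\,\Pi_U,$$
where $\Pi'$ and $\Pi''$ are averages commuting with $s$. The product $\Pi_U$ has
at most $C$ factors. The product $\Pi_V$ has at most $Ck$ factors, which include
$G_{\{v_j,v_{j+1}\}}$ for all $j<k$. Put $y=b(s\Pi_U)-b(\Pi_U)$. Then
$s\cdot\bar x-\bar x=\Pi''\Pi'y$, so it suffices to prove
$\|\Pi'y\|\le\varepsilon\,\Nn$. If $\Nn=0$ then $y=0$, so we can rescale and
assume $\Nn=1$.

\smallskip
{\sl Step 2. Passage to an infinite path.} Fix $h$, and consider any sequence of
harmonic actions, paths and generators as in the statement, with $\Nn=1$ and
$L\to\infty$. The part of our data within distance $3$ of $v_0,\dots,v_j$
consists of a subtree, the colors of its edges, the cyclically ordered points of
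its intervals, their chords and the generator $s$. For each $j$ there are only
finitely many possibilities for it. Passing to a subsequence, we can assume that
it is eventually constant for every $j$.

In the limit we get an infinite monotone path $v_0,v_1,\dots$, and a countable
cyclically ordered set made of the points of the $I_u$, with $u$ within distance
$3$ of the path. Let $\Gamma$ now be the group associated with this set in
Section \ref{chords/sec}. Each of its elements acts in almost all the terms of
the sequence, and moves the origin by a bounded amount, because $\Nn=1$. So
$\Gamma$ acts by affine isometries on the ultraproduct of the Hilbert spaces. It
is enough to prove that $\|\Pi'y\|\le Ch^C\theta^h$ for every such limit action.
Then the lemma follows by contradiction, with $\varepsilon$ equal to twice this
bound.

Let $W$ be the set of the vertices within distance $3$ of $U$. Put
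$R_j=\bigcup_{i\ge j}I_{v_i}$ and $Q_j=P(R_j)$, so that $Q_0\le Q_1\le\cdots$.
The limit action inherits two estimates, from $\Nn=1$ and from Lemma
\ref{tails/thm} respectively.
\begin{itemize}
\item[(A)] $\|b(s')\|\le j+1$, for each generator $s'$ with an endpoint in some
$I_u$ such that $u$ is within distance $3$ of $v_j$.
\item[(B)] $\|(s''-1)b(s')\|\le C(j+1)2^{-j/2}$, for each generator $s'$ with
both endpoints in $I_W$, and each generator $s''$ with both endpoints in $R_k$
and one of them in $I_{v_j}$.
\end{itemize}

We list the points of $R_k$ in increasing order if the depth increases along the
path, and in decreasing order otherwise. In both cases the list runs through
$I_{v_k},I_{v_{k+1}},\dots$ in turn, and consecutive points are joined by the
chords of generators. These generators form a chain which generates
$\Gamma(R_k)$.

\smallskip
{\sl Step 3. The vector $y$ is almost fixed by $\Gamma(R_k)$.} The terms of this
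chain having an endpoint in $I_{v_j}$ are at most $Ch$ in number, and their
indices are at most $3h(j-k+1)$. By Lemma \ref{shift/thm} and (B), every
generator $s'$ with endpoints in $I_W$ satisfies
$$\|(1-Q_k)\,b(s')\|\le Ch^2\sum_{j\ge k}(j-k+1)(j+1)2^{-j/2}
\le Ch^3\,2^{-k/2}.$$
Since $k\ge8$, the sets $I_W$ and $R_k$ are unlinked. So $Q_k$ commutes with
$\Gamma(I_W)$, and $(1-Q_k)b$ is a cocycle on this group. The averages $\Pi_U$
and $s\Pi_U$ are combinations of words of length at most $Ct$ in the generators
$s'$. Hence
\begin{equation}\label{tail/eq}
\|(1-Q_k)\,y\|\le Ch^3\,t\,2^{-k/2}\le Ch^3\theta^h .
\end{equation}

\smallskip
{\sl Step 4. The component $Q_ky$ comes from a vector.} If the depth increases
along the path, then $R_k$ lies in the interval given by the subtree of $v_k$,
and $I_W$ misses this interval. If the depth decreases, then all the points of
$I_W$ are larger than those of $R_k$. In both cases we can go around the circle
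in such a way that we meet first the points of $I_W$, and then those of $R_k$ in
the order of the list. The half-twists about the chords joining consecutive
points form a chain $\sigma_1,\sigma_2,\dots$. For $l=|I_W|\le Ch$, we have
$$\langle\sigma_1,\dots,\sigma_{l-1}\rangle=\Gamma(I_W),\qquad
\Gamma_{>l}=\Gamma(R_k).$$
By (ii), each of the first $l$ terms is a word of length at most $Ckh$ in
generators located within distance $3$ of $V$. The other terms are generators.
So (A) gives $\|b(\sigma_j)\|\le Ch^3j$ for all $j$.

By Lemma \ref{fixed/thm}, there is $z\in Q_k\Hs$ with $\|z\|\le Ch^5$, such that
$Q_kb(g)=z-gz$ on $\Gamma(I_W)$. Then $Q_ky=(1-s)\Pi_Uz$, and therefore
\begin{equation}\label{potential/eq}
\Pi'Q_ky=(1-s)\,\Pi_V\,Q_kz .
\end{equation}

\smallskip
{\sl Step 5. The operator $(1-s)\Pi_VQ_k$ is small.} Let $G_e$ be a factor of
$\Pi_V$ and let $0\le j\le k$. If $e$ contains no $v_i$ with $i\ge j$, then $G_e$
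commutes with $Q_j$. Otherwise, $G_eQ_j$ is within $\delta$ of an orthogonal
projection, by Lemma \ref{gate/thm}, and so is its adjoint $Q_jG_e$. In any case
$$\|G_eQ_j-Q_jG_e\|\le2\delta .$$
If $e=\{v_j,v_{j+1}\}$ with $j<k$, then $G_eQ_j=Q_j$, while
$\|G_eQ_{j+1}-Q_j\|\le\delta$ by Lemma \ref{gate/thm}. Hence
$\|G_e(Q_{j+1}-Q_j)\|\le\delta$. In the product $\Pi_V(Q_{j+1}-Q_j)$ we move the
last factor to the left, until it is next to this $G_e$. We get
$$\|\Pi_V(Q_{j+1}-Q_j)\|\le Ck\delta\qquad(0\le j<k).$$
Similarly $\|(1-s)\Pi_VQ_0\|\le Ck\delta$, because $(1-s)Q_0=0$. Summing these
inequalities, we obtain
$$\|(1-s)\,\Pi_VQ_k\|\le Ck^2\delta\le Ch^7\theta^h .$$
Together with \eqref{tail/eq} and \eqref{potential/eq}, this gives
$\|\Pi'y\|\le Ch^{12}\theta^h$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix $h$, and let $n$ be so large that $L=\lfloor H/2\rfloor\ge L_0$. Let
$\eta_d$ be the mean value of $\eta(v)$ over the $2^d$ vertices of depth $d$.
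Each generator $s$ contributes to a bounded number of the $\eta(v)$, and the
depths of these vertices differ from $d(s)$ by at most $5$. Hence
$$\sum_{d=0}^H\eta_d\le C\,\En(0).$$

For $1\le d\le H$, choose uniformly at random a vertex $v$ of depth $d$, and let
$e$ be the edge joining it to its parent $u$. We extend $e$ to a monotone path of
length $L$ as follows. If $d\le H/2$, the path starts with $u,v$ and then passes
to a uniformly random child at each step. If $d>H/2$, it starts with $v,u$ and
then passes to the parent at each step. In both cases $v_j$ is uniformly
distributed among the vertices of some depth $d_j$, equal to $d-1+j$ in the first
case and to $d-j$ in the second one. By Lemma \ref{local/thm}, and since
$|S_e|\le6h$,
$$2^{-d}\sum_e\sum_{s\in S_e}\|s\cdot\bar x-\bar x\|^2
\le6h\,\varepsilon^2\sum_{j=0}^L\frac{\eta_{d_j}}{(j+1)^2},$$
where $e$ ranges over the $2^d$ edges between the depths $d-1$ and $d$.

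Every $s\in S$ belongs to $S_e$ for such an edge, with $|d(s)-d|\le1$. For each
fixed $j$, any given depth occurs as $d_j$ for at most two values of $d$. So,
summing over $d$, we obtain
$$\En(\bar x)\le Ch\,\varepsilon^2\,\En(0)\le Ch^C\theta^{2h}\,\En(0).$$
The constants depend only on $w$. We choose $h$ such that
$Ch^C\theta^{2h}<1$. Since $\En(\bar x)\ge\En(0)$, it follows that $\En(0)=0$.
Thus, for all large $n$, every harmonic action of $\B_n(w)$ has zero energy at
the origin, and $\B_n(w)$ has property (T).
\end{proof}

\section{Powers of half-twists\label{powers/sec}}

To deal with the negative part of Theorem B, we recall the Euclidean case of the
Burau representation (cf.\ \cite{Cox}, \cite{McM}).

\begin{lemma}\label{euclid/thm}
For $n\ge4$, the group $\B_n$ acts by affine isometries on $\mathbb C^{n-2}$
without fixed points, in such a way that $\sigma_1$ acts as a complex reflection
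with eigenvalue $\zeta=-e^{2\pi i/n}$.
\end{lemma}

\begin{proof}
We have $|1-\zeta|=2\cos(\pi/n)>1$. Consider the tridiagonal matrix of order
$n-1$ with entries $1$ on the diagonal and $1/|1-\zeta|$ next to it. Its
eigenvalues are $1+\cos(j\pi/n)/\cos(\pi/n)$ for $j=1,\dots,n-1$. So it is the
Gram matrix of unit vectors $e_1,\dots,e_{n-1}$ spanning $\mathbb C^{n-2}$. These
vectors are linearly dependent, hence there are affine hyperplanes orthogonal to
them with empty intersection. Let $\sigma_j$ act as the complex reflection with
eigenvalue $\zeta$ in the $j$-th hyperplane.

Any two of the hyperplanes meet, so the relations can be checked on the linear
parts. Reflections along orthogonal vectors commute. On the span of $e_j$ and
$e_{j+1}$, the product $\sigma_j\sigma_{j+1}$ has determinant $\zeta^2$ and trace
$2\zeta+(\zeta-1)^2/|1-\zeta|^2=\zeta$. Together with the Cayley--Hamilton
identity, this gives the braid relation. A fixed point would belong to all the
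hyperplanes.
\end{proof}

\begin{proof}[Proof of Theorem B]
For odd $m$ the braid $\sigma_1^m$ satisfies the hypotheses of Theorem A. For
$m=2$ the group is the symmetric group, which is finite. If $m\ge3$ is odd and
$n=2m$, then $\zeta^m=1$ in Lemma \ref{euclid/thm}, so $\B_{2m}(\sigma_1^m)$ does
not have property (T).

Now let $m\ge4$ be even. The group $\B_4(\sigma_1^4)$ does not have property (T),
by Lemma \ref{euclid/thm} with $n=4$. For $m\ge6$, the group $\B_4(\sigma_1^m)$
maps onto $\B_3(\sigma_1^m)$, and this maps onto the $(2,3,m)$ triangle group.
The latter is an infinite Euclidean or Fuchsian group, so it has a finite index
subgroup mapping onto $\mathbb Z$. Hence $\B_4(\sigma_1^m)$ does not have
property (T) in this case either.

For $n\ge4$, forgetting all the strands except the first four maps the pure braid
group on $n$ strands onto the one on four strands. It takes the $m$-th power of
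any half-twist either to $1$ or to the $m$-th power of a half-twist. So a finite
index subgroup of $\B_n(\sigma_1^m)$ maps onto a finite index subgroup of
$\B_4(\sigma_1^m)$. Therefore $\B_n(\sigma_1^m)$ does not have property (T).
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $n_0$ be given by Theorem A for $w=\sigma_1^m$, and let $N$ be the normal
closure of $\sigma_1^m$ in $\B_n$. By hypothesis $N\subset\Ip\subset\Lp$. The
group $\Lp/N$ has finite index in $\B_n(\sigma_1^m)$, so it has property (T), and
so does its quotient $\Lp/\Ip$. In particular $\Lp/\Ip$ has finite
abelianization, which means that the liftable powers of half-twists span
$H_1(\Lp;\mathbb Q)$. Finally, the action of $\B_n$ on the cosets of $\Lp$
factors through $\B_n(\sigma_1^m)$. A Kazhdan constant of this group gives the
uniform spectral gap.
\end{proof}

We conclude by showing that the hypothesis of Theorem C allows coverings of
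unbounded order. Let $m\ge3$ be odd and $n+1\ge2m$. The group
$\B_{n+1}(\sigma_1^m)$ has an infinite linear image, given by the Burau
representation \cite{Cox}, so it has arbitrarily large finite quotients $Q$. The
fundamental group of the disk with $n$ punctures embeds in $\B_{n+1}$ as the
group of the loops of the last strand, and $\B_n$ acts on it by conjugation. It
is generated by the squares $\sigma_{i,n+1}^2$, hence it maps onto $Q$, because
$m$ is odd. This homomorphism is the monodromy of a regular branched covering of
$B^2$ of order $|Q|$ with $n$ branch points. The $m$-th power of every half-twist
of $\B_n$ is trivial in $Q$, so it preserves the monodromy and is liftable.

\begin{thebibliography}{99}

\bibitem{AALV} D. Aharonov, I. Arad, Z. Landau and U. Vazirani, {\sl The
detectability lemma and quantum gap amplification}, Proc. 41st ACM Symposium on
Theory of Computing (2009), 417--426.

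\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, {\sl Kazhdan's property
(T)}, Cambridge University Press, 2008.

\bibitem{BKL} J. Birman, K. H. Ko and S. J. Lee, {\sl A new approach to the word
and conjugacy problems in the braid groups}, Adv. Math. {\bf 139} (1998),
322--353.

\bibitem{BW} J. Birman and B. Wajnryb, {\sl 3-fold branched coverings and the
mapping class group of a surface}, Lecture Notes in Math. {\bf 1167}, Springer,
1985, 24--46.

\bibitem{Chow} W.-L. Chow, {\sl On the algebraical braid group}, Ann. of Math.
{\bf 49} (1948), 654--658.

\bibitem{Cox} H. S. M. Coxeter, {\sl Factor groups of the braid group}, Proc.
Fourth Canadian Mathematical Congress (Banff, 1957), University of Toronto Press,
1959, 95--122.

\bibitem{FSS} F. Fournier-Facio, R. Sauer and E. Schesler, {\sl Higher
Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem{GK} R. Gohm and C. K\"ostler, {\sl Noncommutative independence from the
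braid group $\mathbb B_\infty$}, Comm. Math. Phys. {\bf 289} (2009), 435--482.

\bibitem{KKN} M. Kaluba, D. Kielak and P. W. Nowak, {\sl On property (T) for
${\rm Aut}(F_n)$ and ${\rm SL}_n(\mathbb Z)$}, Ann. of Math. {\bf 193} (2021),
539--562.

\bibitem{McM} C. T. McMullen, {\sl Braid groups and Hodge theory}, Math. Ann.
{\bf 355} (2013), 893--946.

\bibitem{MP} M. Mulazzani and R. Piergallini, {\sl Lifting braids},
arXiv:math/0107117.

\bibitem{Nit} M. Nitsche, {\sl A human property (T) proof for high-rank
${\rm Aut}(F_n)$}, arXiv:2312.13917.

\bibitem{Sh} Y. Shalom, {\sl Rigidity of commensurators and irreducible
lattices}, Invent. Math. {\bf 141} (2000), 1--54.

\bibitem{Ven} T. N. Venkataramana, {\sl Image of the Burau representation at
$d$-th roots of unity}, Ann. of Math. {\bf 179} (2014), 1041--1083.

\end{thebibliography}

\end{document}
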